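# The Borovik–Cherlin conjecture in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borovik and Cherlin conjectured that a connected, transitive, generically $(n+2)$-transitive permutation group of finite Morley rank on a set of rank $n$ is $\mathrm{PGL}_{n+1}$ acting on projective space. We prove this for all sufficiently large $n$, without assuming the Cherlin–Zilber conjecture.

## 1. Introduction

A definable action of a group $G$ of finite Morley rank on a set $X$ is *generically $t$-transitive* if $G$ has an orbit on $X^t$ whose complement has smaller rank.

**Conjecture** (Borovik–Cherlin [BC, Problem 9]). If a connected group acts faithfully, transitively and generically $(n+2)$-transitively on a set of rank $n\ge1$, then the action is that of $\mathrm{PGL}_{n+1}(F)$ on $\mathbb P^n(F)$ for an algebraically closed field $F$.

**Previous results.**

- Borovik and Cherlin [BC] bounded $t$ by some function of $\operatorname{rk}X$.
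- The conjecture holds for $n=1$ (Hrushovski) and $n=2$ (Altınel–Wiscons [AW1]). See [AW2, AW3] for partial results under extra hypotheses.
- Berkman and Borovik [BB] settled the affine case.
- Freitag and Moosa [FM], building on Popov [Pop], proved it for algebraic groups in characteristic zero. Freitag, Jimenez and Moosa [FJiM] proved it in $\mathrm{DCF}_0$.
- Karhumäki and Ramsey [KR] recently proved it for algebraic groups in all characteristics, and showed that it follows from the Cherlin–Zilber conjecture.

To my knowledge, neither the conjecture nor the bound $t\le n+2$ was known unconditionally for any $n\ge3$.

**Theorem.** *There is an absolute constant $t_0$ with the following property. Let a connected group $G$ of finite Morley rank act definably, faithfully, transitively and generically $t$-transitively on a set $X$ of rank $n\geq 1$, where $t\ge t_0$. Then $t\le n+2$. If $t=n+2$, then $(G,X)$ is definably isomorphic to $(\mathrm{PGL}_{n+1}(F),\mathbb P^n(F))$ for an algebraically closed field $F$.*

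Thus the conjecture holds for every $n\ge t_0-2$. I do not compute $t_0$, and the finitely many ranks $3\le n<t_0-2$ remain open.

**Method.** Freitag, Jaoui and Moosa [FJaM] read multiple transitivity as independence of realisations of a type. A bound on transitivity then forces forking among a few realisations. A similar step occurs here for the fixed set of an involution in an action of least rank. The resulting forking gives a small quotient of a stabiliser (Proposition 5.3).

In [FJaM] the group is algebraic, and Knop's classification finishes the argument. Here we use two new tools: a reflection theorem for Weyl groups (§3), and a substitute for the tangent representation at a fixed point (§4). The use of 2-tori follows [BC].

## 2. Background

We work in a saturated ranked structure; see [BN, ABC]. Groups and actions are definable, except possibly 2-subgroups. We write $d(S)$ for the definable hull of $S$. A group *involves* a finite group if it has it as a definable section.

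A *2-torus* is a divisible abelian 2-group. A *2-unipotent* group is a connected definable 2-group of bounded exponent. A group has *odd type* if it has no nontrivial 2-unipotent subgroup. This includes degenerate type, and it passes to definable sections.

We use the following facts.

**(F1)** [BN, PW] 2-elements lift from quotients. Sylow 2-subgroups are conjugate, and their images in quotients and intersections with normal subgroups are Sylow. For a 2-torus $T$, the group $N(T)/C(T)$ is finite. In odd type, a Sylow 2-subgroup is a finite extension of a maximal 2-torus, which has finite Prüfer rank.

It follows that a group of odd type has finitely many classes of involutions. Apply this to a point stabiliser: in a transitive action of such a group, $C^\circ(a)$ has finitely many orbits on the fixed set of an involution $a$.

**(F2)** In a connected group, centralisers of 2-tori are connected [AB]. In a connected group of odd type, every 2-element lies in a 2-torus [BuC]. In such a group, a maximal 2-torus therefore contains every 2-element centralising it.

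**(F3)** (Hrushovski; [BN, Theorem 11.98]) A faithful transitive group on a strongly minimal set has rank at most 3. If its rank is 2 or 3, it is $\mathrm{AGL}_1(F)$ on $F$ or $\mathrm{PGL}_2(F)$ on $\mathbb P^1(F)$, with $F$ algebraically closed of rank 1. In odd type, $\operatorname{char}F\neq2$.

**(F4)** [BC] Definably primitive permutation groups on sets of rank at most $r$ have rank at most some $\rho(r)$.

**(F5)** (Dotzel–Hamrick [DH]) Let $f$ be a conjugation-invariant, nonincreasing function from the subgroups of a finite 2-group to the nonnegative integers. Suppose that $f$ satisfies the *Borel relation*
$$f(S)+2f(V)=f(S_1)+f(S_2)+f(S_3)$$
whenever $V/S$ is a four-group with subgroups $S_i/S$ of order 2. Then there is a real representation $M$ with $\dim M^S=4f(S)$ for all $S$. (The factor 4 ensures the remaining Borel–Smith conditions.)

**(F6)** By [ST], for large $k$, a finite reflection group in characteristic zero involving $\mathrm{Alt}(k)$ has rank at least $k-1$. Equality holds only for $\mathrm{Sym}(k)$ in its standard representation.

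For a connected abelian group $A$, let $O(A)$ be its largest definable torsion-free subgroup, and put $\lambda(A)=\operatorname{rk}A/O(A)$. Then $\lambda(A)>0$ if $A$ has nontrivial torsion. Since torsion lifts,
$$\lambda(A)\ge\lambda(B)+\lambda(A/B)\qquad\text{for connected }B\le A.\tag{1}$$
For a 2-torus $T$ put $\lambda(T)=\lambda(d(T))$. The next lemma is essentially in [BC].

**Lemma 2.1.** *Let $\Gamma$ act faithfully on $\Omega$, with $\Gamma^\circ$ transitive.*

(a) *Only the identity fixes a generic subset pointwise.*

(b) *Every 2-torus $T\le\Gamma$ has $\lambda(T)\le\operatorname{rk}\Omega$. If equality holds, then $d(T)$ is regular on a generic orbit and $C_\Gamma(T)=d(T)$.*

*Proof.* (a) Choose a finite tuple $\bar x$ with trivial stabiliser. If $g$ fixes a generic subset and $h\in\Gamma^\circ$ is generic over $g,\bar x$, then $g$ fixes $h\bar x$. So $g=1$.

(b) The torsion of $d(T)$ is countable, so by (a) the stabiliser in $d(T)$ of a sufficiently generic point is torsion-free. Its orbit has rank at least $\lambda(T)$. If this orbit is generic, use (a) and the fact that a transitive abelian permutation group is regular and self-centralising. ∎

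The next lemma is a variant of Altınel's lemma in [ABC].

**Lemma 2.2.** *A 2-unipotent group $U$ acting by automorphisms on a connected group $N$ of odd type acts trivially.*

*Proof.* Take a counterexample with $\operatorname{rk}N$ minimal. We may assume that $U$ is faithful and elementary abelian.

If $N$ is abelian and $1\ne u\in U$, then $u$ inverts $[N,u]$. A proper $[N,u]$ would also be centralised, hence trivial. So every $u\neq1$ inverts $N$, which is absurd.

If $1<Z^\circ(N)<N$, then $U$ centralises $Z^\circ(N)$ and $N/Z^\circ(N)$. Each map $x\mapsto[x,u]$ is then a homomorphism with connected image of exponent at most 2, so it is trivial. Thus $Z(N)$ is finite, and after factoring it out we may assume $Z(N)=1$.

Work in $N\rtimes U$. If $z$ centralises $U$ but not $N$, then $C^\circ(z)=C_N^\circ(z)\times U$ by minimality. So $U$ is the unique maximal 2-unipotent subgroup of $C(z)$.

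Only finitely many elements of $U$ induce inner automorphisms of $N$. Choose $u,v\in U\setminus\{1\}$ such that $uv$ does not. For $g\in N$, the group $d(uv^g)$ contains an involution $z\in N\cup Nuv$, and $z$ cannot centralise $N$. It commutes with $u$ and $v^g$, so it normalises $U$ and $U^g$. It centralises them because $NU/N$ is abelian. By uniqueness $U=U^g$. Hence $[N,U]\le N\cap U=1$. ∎

A *chief factor* of a connected group is a quotient $V_1/V_0$ of connected normal subgroups $V_0<V_1$ with no such subgroup strictly between them. The Jordan–Hölder theorem holds up to equivariant isogeny, and isogenous factors have the same centraliser.

**Lemma 2.3.** *There is a function $\beta$ such that, if a connected group $K$ acts faithfully with all orbits of rank at most $r$, then $\operatorname{rk}K/C_K(V)\le\beta(r)$ for every chief factor $V$.*

*Proof.* Induct on $r$; for $r=0$ the group is trivial. The group is faithful on a finite union of orbits, so by Jordan–Hölder we may assume it is transitive. Let $H$ be a maximal proper connected subgroup containing a connected point stabiliser. Either $H$ is normal, or $N_K(H)$ is a maximal definable subgroup with connected component $H$. In both cases $H$ contains a connected $N\trianglelefteq K$ with $\operatorname{rk}K/N\le\max(r,\rho(r))$. The orbits of $N$ have rank less than $r$.

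If $N$ centralises $V$ we are done. Otherwise we may take $V$ to be a section of $N$. Let $W\le V$ be a chief factor of $N$. By Jordan–Hölder, $C_N(W)$ has finitely many $K$-conjugates, so it is normal in $K$. It therefore centralises the conjugates of $W$, which generate $V$. Take $\beta(r)=\max(r,\rho(r))+\beta(r-1)$. ∎

## 3. Reflections

Let $L$ be connected of odd type, with maximal 2-torus $T$. The finite group $W(L)=N_L(T)/C_L(T)$ acts faithfully on the rational Tate module $V$ of $T$. This is a $\mathbb Q_2$-vector space whose dimension is the Prüfer rank of $T$. Reflections of finite order on $V$ have order 2.

Let $W_r(L)$ be the subgroup generated by the reflections, and let $r(L)$ be the codimension of its fixed space. Part (a) below is an analogue of the Dwyer–Wilkerson theorem on $p$-compact groups.

**Proposition 3.1.**

(a) *Every 2-element of $W(L)$ lies in $W_r(L)$.*

(b) *If $S\le T$ is a 2-torus central in $L$, then $r(L)\le\lambda(T)-\lambda(S)$. If $r(L)=\lambda(T)$, then $r(L)=\dim V$.*

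(c) *For large $k$, if $W(L)$ involves $\mathrm{Alt}(k)$, then so does $W_r(L)$, and $r(L)\ge k-1$.*

*Proof.* We first show that a Weyl group of even order contains a reflection. Take a counterexample $L$ of minimal rank. Factoring out the centre removes only a trivial summand of $V$, and preserves the Weyl group and its reflections. So $Z(L)$ is finite, and we may assume $Z(L)=1$.

Lift any involution of $W(L)$ to a 2-element $j$. By minimality,
$$j\notin C^\circ(a)\quad\text{for every involution }a\in T.\tag{2}$$
By (F2), $j$ centralises no nontrivial subtorus of $T$. So every involution of $W(L)$ inverts $T$. Also $j^2\in T$, and $j$ lies in a 2-torus. If $j^2\ne1$, the involution of $\langle j\rangle$ would violate (2). Hence $j^2=1$.

The group $E=\{a\in T:a^2=1\}$ centralises $j$, so it normalises a maximal 2-torus $T'$ of $C(j)$. By (F2), $T'$ is maximal in $L$ and contains $j$. By (2), no involution of $E$ centralises $T'$, so each inverts $T'$. This forces $|E|=2$. Then $\dim V=1$ and $j$ acts as a reflection, a contradiction.

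(a) Let $w\neq1$ be a 2-element, and induct on $\operatorname{codim}V^w$. Apply the above to the centraliser of the divisible part of $C_T(w)$. Its Weyl group contains $w$, so it contains a reflection $s$, which fixes $V^w$ pointwise. By Sylow's theorem we may assume that $\langle s,w\rangle$ is a 2-group.

Cyclotomic polynomials of 2-power order are irreducible over $\mathbb Q_2$. So every 2-element $x$ has $\det x=(-1)^{\operatorname{codim}V^x}$. Hence $V^{sw}\supsetneq V^w$, and induction applies to $sw$.

(b) Choose reflections $s_1,\dots,s_{r(L)}$ with independent fixed hyperplanes. The groups $C^\circ_{d(T)}(s_1,\dots,s_i)$ contain $d(S)$, and their Prüfer 2-ranks drop by one at each step. Apply (1).

(c) By (a), $W_r(L)$ is normal of odd index. Apply (F6). ∎

## 4. A substitute for the tangent representation

The first lemma is a fusion argument in the style of Glauberman's work on automorphisms centralising a Sylow 2-subgroup.

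**Lemma 4.1.** *Let a finite 2-group $R$ act on a group $K$, centralising a Sylow 2-subgroup $P$. Let $x\in R'$ and $g\in K$. If $\langle x,x^g\rangle\le K\rtimes R$ is a 2-group, then $x^g=x$.*

*Proof.* The Sylow 2-subgroups of $KR$ are the $K$-conjugates of $PR=P\times R$. So it suffices to show that $x^g\in PR$ implies $x^g=x$.

First let $x=u$ be an involution in $Z(R)\cap R'$, and suppose $u^g=ua$ with $a\in P$. Conjugating in $C(u)$, we may assume that $PR$ contains a Sylow 2-subgroup of $C(u,ua)$. Then $Q=C_P(a)$ is Sylow in $C_K(u,ua)$.

Since $PR$ is Sylow in $C(u)$, there is $h\in K$ with $(ua)^h=u$ and $(QR)^h\le PR$. Write $u^h=ub$ with $b\in P$. Then $Q^h\le C_P(b)\le C_K(ub,u)$, so $Q^h=C_P(b)$. As $b\in Q^h$, we get $C_P(Q^h)=Z(Q^h)$. Thus $r^h\in Z(Q^h)\,r$ for all $r\in R$. So $h$ centralises $R'$, and $u^h=u=(ua)^h$. Hence $a=1$.

In general, induct on $|R|$. We may assume $R'\neq 1$ and choose $u$ as above. If $x^g\in PR$, then both $u$ and $u^g$ centralise $x^g$. By Sylow's theorem there is $c\in C_K(x^g)$ such that $\langle u,u^{gc}\rangle$ is a 2-group. The first case gives $gc\in C_K(u)$. Induction, applied to $R/\langle u\rangle$ acting on $C_K(u)$, gives $x^g=x^{gc}\in x\langle u\rangle$. Since $x^g\in xK$, we have $x^g=x$. ∎

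**Proposition 4.2.** *Let $\Gamma$ act faithfully on $\Omega$, with $K=\Gamma^\circ$ transitive. Let $R\le\Gamma_y$ be a finite 2-group centralising a Sylow 2-subgroup of $K$. Then $R'$ has a faithful real representation $M$ with*
$$\dim M^S=4f(S),\qquad f(S):=\operatorname{rk}\,(C_K(S)\,y),$$
*for all $S\le R'$. In particular $\dim M=4\operatorname{rk}\Omega$.*

*Proof.* The function $f$ is nonincreasing and conjugation-invariant. By Lemma 2.1, $f(S)<f(1)$ for $S\ne1$. By (F5) it remains to check the Borel relation.

We have $f(S)=\operatorname{rk}C_K(S)-\operatorname{rk}C_{K_y}(S)$. Let $V/S=\{1,a,b,c\}$ be a four-group section of $R'$, and let $D$ be $C_K(S)$ or $C_{K_y}(S)$. It suffices to prove
$$\operatorname{rk}D+2\operatorname{rk}C_D(V)=\operatorname{rk}C_D(a)+\operatorname{rk}C_D(b)+\operatorname{rk}C_D(c).\tag{3}$$
We use square roots as in [BBC]. Work in $D\rtimes(V/S)$ and put $\mathcal I=a^D$. By Lemma 4.1, distinct elements of $\mathcal I$ never generate a 2-group.

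Let $x,x'\in\mathcal I$. The group $B=d(xx')$ is inverted by $x$. For a 2-element $h\in B$, the group $\langle x,x^h\rangle$ is a 2-group, so $x^h=x$ and $h^2=1$. By Sylow's theorem in $B\langle x\rangle$, the element $x'$ is $B$-conjugate to $x$. So $xx'$ is a square in $B$, and $B$ is 2-divisible. These two facts show that $B$ has no involutions.

Consequently there is a unique *midpoint* $m\in\mathcal I$ with $x^m=x'$. It is $xh$, where $h$ is the unique square root of $xx'$ in $B$. Also $x'=x^h$, so any automorphism fixing $x$ and $x'$ fixes an element conjugating one to the other. Thus the fixed set $\mathcal I^b$ is a single $C_D(b)$-orbit, of rank $\operatorname{rk}C_D(b)-\operatorname{rk}C_D(V)$. The same holds for $c$.

Send $x\in\mathcal I$ to the midpoint of $x$ and $x^b$. This is a $C_D(b)$-equivariant map $\mathcal I\to\mathcal I^b$. Its fibre over $a$ is $\{x:x^a=x^b\}=\mathcal I^c$. So $\operatorname{rk}\mathcal I=\operatorname{rk}\mathcal I^b+\operatorname{rk}\mathcal I^c$, which is (3). ∎

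To find suitable groups $R$, let $\Gamma$ have odd type, let $S$ be a Sylow 2-subgroup with maximal 2-torus $T$, and put $P=S\cap\Gamma^\circ$. By (F2), $C_P(T)=T$. So $C_S(T)$ centralises both $T$ and $P/T$, and induces an abelian group on $P$. That is,
$$C_S(T)'\ \text{centralises}\ P.\tag{4}$$
Moreover $C_S(T)'$ is finite, by Schur's theorem on central-by-finite groups.

**Corollary 4.3.** *For each $r$ there is $j(r)$ such that, if $\Gamma$ has odd type and acts faithfully on a set of rank at most $r$ with $\Gamma^\circ$ transitive, then $\Gamma$ does not involve $\mathrm{Alt}(j(r))$.*

*Proof.* It suffices to bound the derived length of a Sylow 2-subgroup $S$. A finite 2-group with a faithful real representation of bounded dimension has bounded derived length, since its complex representations are monomial.

Choose $S$ to contain a Sylow 2-subgroup $S_y$ of a point stabiliser. With $P,T$ as above, $S=PS_y$. The finite group $S/C_S(T)$ acts faithfully on $\bar A=d(T)/O(d(T))$, which has rank at most $r$.

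Ranks of centralisers in $\bar A$ satisfy the Borel relation. Indeed, under a four-group, an abelian group with finitely many involutions is the sum of its four eigenspaces, up to finite kernel and finite index. By (F5), $S/C_S(T)$ has bounded derived length, and hence so does $P$.

Finally, (4) and Proposition 4.2 bound the derived length of $C_{S_y}(T)''$, and hence that of $S_y$. ∎

## 5. An action of least rank

From now on $t$ is larger than a suitable absolute constant. Let $(G,X)$ be any action satisfying the hypotheses of the Theorem for this $t$, with $n=\operatorname{rk}X$ **as small as possible**. Projective space shows that $n\le t-2$. It suffices to prove that $n=t-2$ and that $(G,X)$ is projective.

By minimality, $X$ has no infinite quotient of smaller rank. So every nontrivial connected normal subgroup of $G$ is transitive.

**Lemma 5.1.** *If $G$ does not have odd type, the desired conclusion holds.*

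*Proof.* Let $N$ be a minimal nontrivial connected normal subgroup. If $N$ is abelian, it is regular, and a point stabiliser acts on it generically $(t-1)$-transitively by automorphisms. By [BB, Theorem 1] such an action requires $t-1\le\operatorname{rk}N$, which is false. So $N$ is quasisimple with finite centre.

If $C_G^\circ(N)\ne1$, then $N$ and $C_G^\circ(N)$ are commuting transitive groups, so they are regular and definably isomorphic. Thus if $N$ had odd type, so would $C_G(N)$, and by Lemma 2.2 so would $G$.

By the main theorem of [ABC], a simple group with a nontrivial 2-unipotent subgroup is algebraic over an algebraically closed field $F$ of characteristic 2. This applies to $N/Z(N)$. Connected groups of automorphisms of such a group are inner [BN, Theorem 8.4], so $G=NC_G^\circ(N)$. Since $\operatorname{rk}G\ge tn>2n$, we get $G=N$.

Let $H$ be the image of a point stabiliser in $\bar G=G/Z(G)$. Suppose $H$ is Zariski dense. Then a minimal nontrivial connected normal subgroup $S$ of $H^\circ$ is dense, hence simple. In positive characteristic, a simple definable linear group is definably isomorphic to an algebraic group over $F$ [Poi, Theorem 1]. By Borel–Tits [BT], its dense embedding in $\bar G$ is a field embedding followed by an isogeny. So the two algebraic groups have the same dimension, and $S=\bar G$ by rank. This is a contradiction.

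Thus the Zariski closure $\bar H$ is proper. The variety $\bar G/\bar H$ has dimension $d$ with $d\operatorname{rk}F\le n\le t-2$, and the action on it is generically $t$-transitive. By the algebraic case of the conjecture [KR, Theorem 2.9(a)], it is $\mathbb P^d$ under $\mathrm{PGL}_{d+1}$. Hence $d=n=t-2$, and $H=\bar H$ because parabolic subgroups are connected.

Finally, $G$ is algebraic, being a perfect central extension of finite Morley rank of $\bar G$ [AC]. The preimage of $H$ is a connected parabolic subgroup, so it equals the point stabiliser. As it contains $Z(G)$, we get $Z(G)=1$. ∎

**Assume from now on that $G$ has odd type.**

A tuple of length $k\le t$ is in *general position* if it lies in the generic $G$-orbit on $X^k$. This does not depend on its ordering. For a set $B$ in general position, let $G_B$ and $\Gamma_B$ be its pointwise and setwise stabilisers, so that $\Gamma_B/G_B=\mathrm{Sym}(B)$.

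If $|B|<t$, let $\Omega_B$ be the set of $x$ with $(B,x)$ in general position. Then $G_B^\circ$ is transitive and generically $(t-|B|)$-transitive on $\Omega_B$, and $\Gamma_B$ is faithful on it.

Fix $x_1,\dots,x_t$ in general position, and write $G_k,\Gamma_k$ for the stabilisers of $\{x_1,\dots,x_k\}$. Choose maximal 2-tori $T_k$ of $G_k$ with $T_t\le\dots\le T_0$.

By the Frattini argument, $N_{\Gamma_k}(T_k)$ induces $\mathrm{Sym}(k)$ on $\{x_1,\dots,x_k\}$. So for $k\ge t/2$, the group induced by $C_{\Gamma_k}(T_k)$ is either trivial or contains $\mathrm{Alt}(k)$. Call $k$ **split** if it is trivial.

**Lemma 5.2.**

(a) *If $k$ is split, then $W(G)$ involves $\mathrm{Alt}(k)$. In particular, $t$ is not split.*

(b) *If $k$ is split and $k+1$ is not, then $n\ge k-1+\lambda(T_{k+1})$.*

(c) *Suppose $G_{t-1}$ has a definable section that is a direct product of $n$ groups, each containing a nontrivial 2-torus. Then $t-1$ is split.*

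*Proof.* Put $S=1$ in (a) and $S=T_{k+1}$ in (b). The group $L=C_G(S)$ is connected and contains $T_0$, and $L\cap\Gamma_k$ induces at least $\mathrm{Alt}(k)$. By the Frattini argument and splitting, $N_L(T_k)/C_L(T_k)$ involves $\mathrm{Alt}(k)$.

By the Frattini argument in $C_L(T_k)$, this group is a quotient of the stabiliser of $T_k$ in $W(L)$. Proposition 3.1 and Lemma 2.1 give $k-1\le n-\lambda(S)$. This proves (a) and (b).

In (c), inequality (1) gives $\lambda(T_{t-1})\ge n$. By Lemma 2.1, $C_G(T_{t-1})=d(T_{t-1})\le G_{t-1}$. ∎

The next proposition turns a bound on transitivity into forking, as in [FJaM].

**Proposition 5.3.** *Let $a\in G$ be an involution, and let $Y$ be an orbit of $C_G^\circ(a)$ on its fixed set, of rank $n-d>0$. Let $m\le t$ be maximal such that a generic $m$-tuple of $Y$ is in general position.*

(a) *$C_G^\circ(a)$ is generically $m$-transitive on $Y$, and $m\le t-1$.*

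(b) *For $B$ in general position of size $m-1$, the group $G_B^\circ$ has a transitive action on a set of rank at most $d^2$ whose kernel is intransitive on $\Omega_B$.*

*Proof.* (a) By (F1), $C_G^\circ(a)$ has finitely many orbits on the tuples of $Y^m$ in general position, so one of them is generic. Since $d\ge1$ by Lemma 2.1, minimality of $n$ gives $m<t$.

(b) Work over a model defining everything so far. Take an infinite independent sequence of generic points of $Y$, and translate it by an element of $G$ generic over it. The result is an indiscernible set $y_1,y_2,\dots$.

The ranks $c_i=\operatorname{rk}(y_i/y_1\dots y_{i-1})$ are nonincreasing. They equal $n$ for $i\le m$ and lie in $[n-d,n-1]$ for $i>m$. So there is $j$ with $m\le j\le m+d-1$ and $c_{j+1}=c_{j+2}=n-e$, where $1\le e\le d$.

For a $j$-element index set $I$, let $p_I$ be the global nonforking extension of $\operatorname{stp}(y_i/y_I)$, for any $i\notin I$. Since $c_{j+1}=c_{j+2}$, we have $p_I=p_{I'}$ when $|I\cup I'|=j+1$. So all $p_I$ equal one type $p$, of rank $n-e$.

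Its canonical base $z$ is algebraic over every $y_I$. It follows that $y_1,\dots,y_j$ are independent realisations of $p$ over $z$. Hence $\operatorname{rk}(z)\le jn-j(n-e)=je$. For $B=(y_1,\dots,y_{m-1})$ we obtain
$$\operatorname{rk}(z/B)=\operatorname{rk}(z)-(m-1)e\le d^2.$$

A generic translate of the sequence has the same type as the sequence. So the $G$-orbit of $(B,p)$ has rank at most $\operatorname{rk}(B,z)$. The orbit of $B$ has rank $\operatorname{rk}(B)$. Therefore the stabiliser of $p$ in $G_B^\circ$ has corank at most $d^2$.

The type $p$ is nongeneric, and it concentrates on $\Omega_B$ because $y_m\in\Omega_B$. So its stabiliser is not transitive on $\Omega_B$. Use the action on the cosets of this stabiliser. All choices of $B$ are $G$-conjugate. ∎

## 6. The split case

**Proposition 6.1.** *If $t-1$ is split, then $n=t-2$ and $(G,X)\cong(\mathrm{PGL}_{n+1}(F),\mathbb P^n(F))$.*

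*Proof.* **Step 1: the torus.** By Lemma 5.2 and Proposition 3.1,
$$t-2\le r(G)\le\lambda(T_0)\le n.$$
So equality holds throughout, and $W_r(G)=\mathrm{Sym}(n+1)$ acts on $V$ by the standard representation.

This representation is absolutely irreducible, and all automorphisms of $\mathrm{Sym}(n+1)$ are inner. So $W(G)$ is generated by $W_r(G)$ and scalars. The only roots of unity in $\mathbb Q_2$ are $\pm1$, so $W(G)=W_r(G)$ by Proposition 3.1(a).

By the proof of Lemma 5.2, the stabiliser of $T_{t-1}\ne1$ in $W(G)$ contains $\mathrm{Alt}(n+1)$. By irreducibility, $T_{t-1}=T_0=:T$. By Lemma 2.1, $A=d(T)$ equals $C_G(T)$ and is regular on a generic orbit $Ay$.

Relabel the first $t-1$ points as $J=\{x_0,\dots,x_n\}$. The subgroup $N_{\Gamma_J}(T)/A$ of $W(G)$ maps onto $\mathrm{Sym}(J)$. Hence
$$N_G(T)=A\rtimes W\le\Gamma_J,\qquad W:=N_G(T)_y\cong\mathrm{Sym}(J).$$
The transposition $(i\,j)$ acts as a reflection, whose root we write as $\varepsilon_i-\varepsilon_j\in V^*$.

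**Step 2: projective lines.** Let $a=(0\,1)\in W$. The chain in Proposition 3.1(b), started with $s_1=a$, shows that $\operatorname{rk}C_A(a)\geq n-1$. So $Y=C_G^\circ(a)y$ has rank $n-1$. Apply Proposition 5.3 with $d=1$.

Suppose $m=t-1$. Replace $(a,Y)$ by a conjugate so that $J$ lies in the generic orbit of $C=C_G^\circ(a)$ on $Y^{t-1}$. Conjugating further in $G_J$, we may assume that $a$ normalises $T$. Then $a\in N_{G_J}(T)=A$, so $A\le C$. As $C\cap\Gamma_J$ induces $\mathrm{Sym}(J)$, the Frattini argument gives $N_G(T)\le C$.

Let $C_0$ be the kernel of $C$ on $Y$. If $T\cap C_0$ were finite, then $r(C/C_0)\ge n>\operatorname{rk}Y$, which is impossible. So $T\le C_0$ by irreducibility. Then $C=C_0N_G(T)$ and $A\le C_0$, so $Y$ is finite. This is a contradiction.

Hence $m\le t-2$. Let $N$ be the kernel in Proposition 5.3(b). By (F3), $G_B^\circ/N$ has rank at most 3. It is generically $(t-m+1)$-transitive on the infinite set $\Omega_B/N$. So $m=t-2$, and $G_B^\circ$ acts on $\Omega_B/N$ as $\mathrm{PGL}_2$ on a projective line. Here $|B|=n-1$.

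**Step 3: coordinates.** For $1\le i\le n$ put $B_i=J\setminus\{x_0,x_i\}$. Step 2 gives $G_{B_i}^\circ$-equivariant maps $\pi_i:\Omega_{B_i}\to\mathbb P^1(F_i)$. The images of $x_0,y,x_i$ are distinct, and we normalise them to be $0,1,\infty$. Then $A$ acts on the $i$th line by a character $z_i:A\to F_i^*$.

A Sylow 2-subgroup of $G_{B_i}^\circ$ containing $T$ maps onto one of $\mathrm{PGL}_2(F_i)$. So $z_i|_T$ is nontrivial, and is inverted by an element of $N_G(T)$ fixing $B_i$ pointwise. That element lies in $A\,(0\,i)$. Thus $z_i|_T$ is a nonzero multiple of $\varepsilon_i-\varepsilon_0$. These roots are independent, so the image of $A$ in $\prod F_i^*$ contains all 2-elements. It is therefore the whole product.

Put $I=J\setminus\{x_0\}$ and $K=G_I^\circ$. The map $\pi=(\pi_i):\Omega_I\to\prod F_i$ is $K$-equivariant and has image of rank $n$, so its fibres are finite. Hence $K\to\prod\mathrm{AGL}_1(F_i)$ has finite, central kernel. The kernel lies in $C_G(T)=A$, so it fixes $x_0\in\Omega_I$ and is trivial.

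Since $\operatorname{rk}K\ge2n$, we get $K=\prod\mathrm{AGL}_1(F_i)$. The stabiliser of the origin is $A$, so $\pi$ is a bijection. Moreover
$$\operatorname{rk}G=n\cdot n+2n=n(n+2).$$

**Step 4: identification.** The group $\mathrm{Sym}(I)\le W$ normalises $K$ and $A$ and fixes $x_0$ and $y$. It permutes the minimal normal subgroups $F_i^+$ of $K$ as it permutes the roots. The induced additive bijections preserve $1$ and carry multiplications to multiplications, so they are field isomorphisms.

An infinite field of finite Morley rank has no nontrivial finite group of definable automorphisms. So we may identify all the $F_i$ with one field $F$, with $\mathrm{Sym}(I)$ permuting the coordinates of $\Omega_I=F^n$.

Now $z_i|_T=c(\varepsilon_i-\varepsilon_0)$ with $c$ independent of $i$. So conjugation by $(0\,1)$ acts on $T$, and hence on $A=d(T)$, by
$$(z_1,\dots,z_n)\mapsto(1/z_1,\,z_2/z_1,\dots,z_n/z_1).$$
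The same formula gives its action on $Ay=(F^*)^n$.

Consider the pairs in $G\times\mathrm{PGL}_{n+1}(F)$ that agree on a generic subset of $F^n$. By Lemma 2.1 they form the graph of a definable isomorphism between subgroups. Its image contains the translations, the diagonal matrices and the permutation matrices, so it is $\mathrm{PGL}_{n+1}(F)$. By rank, its domain is $G$. The two transitive actions agree generically, so they have the same stabiliser at a generic point of $F^n$, and are isomorphic. ∎

## 7. An involution with a large fixed set

For the rest of the paper, suppose that $t-1$ is **not** split. We derive a contradiction.

**Proposition 7.1.** *There is an involution as in Proposition 5.3 with $d\le d_0$, where $d_0$ is an absolute constant.*

*Proof.* **Step 1: choosing a stabiliser.** Let $k\le t-1$ be maximal with $\lambda(T_k)-\lambda(T_{k+1})\le1$. It exists because $\lambda(T_0)\le n$. For $k\le j\le t-1$ we have $\lambda(T_{j+1})\ge2(t-1-j)$. Taking $j=k$ gives $k\ge t/2$.

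If some $j\in[k,t-2]$ were split, Lemma 5.2(b) for the largest such $j$ would give
$$n\ge j-1+2(t-1-j)\ge t-1.$$
So neither $k$ nor $k+1$ is split.

Put
$$K=G_k^\circ,\quad y=x_{k+1},\quad S_0=T_{k+1},\quad \Delta=K\,C_{\Gamma_k}(T_k),\quad H=C_{\Delta_y}(S_0).$$
By the Frattini argument $\Delta\trianglelefteq\Gamma_k$, and $\Delta=K\Delta_y$.

Let $\Theta$ be the normaliser of $S_0$ in $(\Gamma_k)_y$. Its normal subgroups $\Theta\cap\Delta$ and $C_\Theta(S_0)$ both induce at least $\mathrm{Alt}(k)$. For the first, use that $k$ is not split and the Frattini argument in $K_y$. For the second, use that $k+1$ is not split. Their commutator lies in $H$, so $H$ induces at least $\mathrm{Alt}(k)$.

**Step 2: a representation.** Let $U$ be a Sylow 2-subgroup of $\mathrm{Alt}(32)$, so that $U'''\ne1$. Put $q=\lfloor k/32\rfloor$. Then $U^q\rtimes\mathrm{Alt}(q)\le\mathrm{Alt}(k)$, and $4n\le300q$.

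Let $Q$ be a Sylow 2-subgroup of the preimage of $U^q$ in $H$. Extend it to a Sylow 2-subgroup $S$ of $\Delta$, with maximal 2-torus $T\ge S_0$, and put $P=S\cap K$. Since $N_\Delta(T)$ is the product of its normal subgroups $N_K(T)$ and $C_\Delta(T)$, we have $S=P\,C_S(T)$.

As $Q$ centralises $S_0$, its image in $\operatorname{Aut}T$ lies in $W(C_K(S_0))$. Now $r(C_K(S_0))\le\lambda(T)-\lambda(S_0)\le1$. By Proposition 3.1(a), this image has order at most 2. So $Q'\le C_S(T)$. By (4), $Q''$ is finite and centralises $P$.

Proposition 4.2 gives a faithful real representation $M$ of $E=Q'''$, of dimension $4n$. Its function $f$ is invariant under $N_H(E)$.

The group $E$ maps onto $(U''')^q$. By the Frattini argument, elements of $N_H(Q)$ induce all even permutations of the $q$ factors. So there is a finite group $N\le\operatorname{Aut}E$ that preserves $f$ and maps onto $\mathrm{Alt}(q)$.

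Choose $N$ minimal, and let $N_0$ be the kernel of this map. No proper subgroup of $N$ maps onto $\mathrm{Alt}(q)$. So $N$ is perfect, and all its proper normal subgroups lie in $N_0$.

**Step 3: an elementary abelian subgroup.** Let $D\le E$ be minimal among $N$-invariant subgroups not centralised by $N$. Then $Z=C_D(N)$ contains every proper $N$-invariant subgroup of $D$, including the Frattini subgroup. The three subgroups lemma gives $D=[D,N]$ and $Z\le Z(D)$.

So $D/Z$ is a nontrivial irreducible $\mathbb F_2N$-module. Its dimension $e$ satisfies $2^{e^2}\ge q!/2$, so $e\ge\sqrt q$.

Suppose $D$ is nonabelian. Take an irreducible complex constituent of $M|_D$ that is nontrivial on $D'$. Its central character defines a nonzero $N$-invariant commutator form on $D/Z$. The form is nondegenerate by irreducibility, so the constituent has dimension $2^{e/2}$. This exceeds $300q$, a contradiction.

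Hence $D$ is abelian. Since squares lie in $Z$ and $D=[D,N]$, it is elementary abelian.

**Step 4: an element of small support.** Let $\mathcal X$ be the set of nontrivial characters of $D$ occurring in $M$. The multiplicity of $\chi\in\mathcal X$ is $4(f(\ker\chi)-f(D))$, so it is $N$-invariant.

Since $D=[D,N]$, every stabiliser $N_\chi$ is proper, and so does not map onto $\mathrm{Alt}(q)$. Thus $\mathrm{Alt}(q)$ has no fixed point on $\mathcal X/N_0$. For large $q$, its only nontrivial transitive action of degree at most $300q$ is the natural one [DM, Theorem 5.2A]. So there is an equivariant map $\mathcal X\to\{1,\dots,q\}$. Each fibre has total multiplicity at most $300$.

Consider the preimage in $N$ of $\mathrm{Alt}(\{1,\dots,301\})$. It acts on the remaining fibres through a subgroup of a power of $\mathrm{Sym}(300)$, which does not involve $\mathrm{Alt}(301)$. So some $\sigma\in N$ moves a character in $\mathcal X$ but fixes all characters outside the first 301 fibres.

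Choose $x\in D$ with $a=[x,\sigma]\ne1$. Every $\sigma$-fixed character is trivial on $a$. So $f(\langle a\rangle)>0$ and $4(n-f(\langle a\rangle))\le300\cdot301$. Take $Y=C_G^\circ(a)y$ and $d_0=75\cdot301$. ∎

## 8. The non-split case is impossible

Put $I=\{x_1,\dots,x_{t-2}\}$, $L=G_I^\circ$ and $\Omega=\Omega_I$. The group $L$ is generically 2-transitive on $\Omega$.

**Proposition 8.1.** *There is a $\Gamma_I$-equivariant surjection $\pi_I:\Omega\to\Pi$, with $\Pi$ infinite, such that the group induced by $\Gamma_I$ on $\Pi$ does not involve $\mathrm{Alt}(t-2)$. If $\operatorname{rk}\Pi=1$, then $G_{t-1}^\circ$ induces the full stabiliser of $\pi_I(x_{t-1})$ in this group.*

*Proof.* Apply Propositions 7.1 and 5.3 with $B\subseteq I$. The resulting kernel is normal in $G_B^\circ$ and intransitive on $\Omega_B$, so it has no generic orbit. Thus $L$ acts on a set of rank at most $d_0^2$, with a kernel $L_0$ that is intransitive on $\Omega$.

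Let $M\ge L_0^\circ$ be maximal among connected normal subgroups of $L$ intransitive on $\Omega$. Put $r=\operatorname{rk}\Omega/M\ge1$. Choose a chief factor $V/M$ and put $D=C_L^\circ(V/M)$. By Lemma 2.3,
$$\operatorname{rk}L/D\le b:=\beta(d_0^2).$$
Let $\mathcal M$ and $\mathcal D$ be the finite sets of $\Gamma_I$-conjugates of $M$ and $D$.

**Step 1: containments.** The group $V$ is transitive, and the kernel of $L$ on $\Omega/M$ has connected component $M$. The centraliser of a transitive group is semiregular. So either $D=M$, or $D$ is transitive and $\operatorname{rk}D/M=r$.

Let $M'\in\mathcal M$ be contained in $D'\in\mathcal D$. Comparing ranks shows:
$$\text{point stabilisers of }D'\text{ on }\Omega/M'\text{ have connected component }M'.\tag{5}$$

If $D'\ne M'$, then $D'/M'$ is a chief factor, since smaller nontrivial connected normal subgroups would be transitive of rank less than $r$. Two distinct such factors commute, so each is the connected centraliser of the other in $L/M'$. In that case they are nonabelian, hence nonsolvable, and $r\ge3$.

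So each $M'$ lies in at most two members of $\mathcal D$, and in at most one if $r\le2$.

**Step 2: $|\mathcal D|\le t-3$.** Choose a maximal sequence $M_1,\dots,M_h\in\mathcal M$ such that $\Omega\to\prod\Omega/M_i$ is surjective. Then $hr\le n$.

Suppose that a conjugate $(M',V',D')$ of $(M,V,D)$ has $M_i\not\le D'$ for all $i$. Then the iterated commutator $[V',M_1,\dots,M_h]$ maps onto $V'/M'$, so it is transitive on $\Omega/M'$. It also lies in every $M_i$. We could therefore append $M'$ to the sequence, contrary to maximality.

By Step 1, $|\mathcal D|\le n/r$ if $r\le2$, and $|\mathcal D|\le2n/r$ in general. So $|\mathcal D|\ge t-2$ would force $r=1$ and $h=n$.

In that case, by (F3), $L$ induces $\mathrm{AGL}_1$ on every $\Omega/M_i$, or $\mathrm{PGL}_2$ on every $\Omega/M_i$. It induces the full product of these groups. For $\mathrm{AGL}_1$ this holds because the image has rank at least $2n$. For $\mathrm{PGL}_2$ it holds because the groups are simple and the kernels are distinct.

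The map $\Omega\to\prod\Omega/M_i$ has finite fibres. So the image of $L_{x_{t-1}}$ contains a product of $n$ multiplicative groups. By Lemma 5.2(c), $t-1$ is split, a contradiction.

**Step 3: the quotient.** For $D'\in\mathcal D$, let $\Pi_{D'}$ be the image of $\Omega$ in the product of the $\Omega/M'$ with $M'\in\mathcal M$ and $M'\le D'$. By (5), the group induced by $D'$ on it has rank at most $\operatorname{rk}\Pi_{D'}$. Generic 2-transitivity gives
$$2\operatorname{rk}\Pi_{D'}\le b+\operatorname{rk}\Pi_{D'}.$$
So $\operatorname{rk}\Pi_{D'}\le b$. By Corollary 4.3, the group induced on $\Pi_{D'}$ by $N_{\Gamma_I}(D')$ does not involve $\mathrm{Alt}(t-2)$.

Let $\Pi$ be the image of $\Omega$ in $\prod_{D'}\Pi_{D'}$. The group induced by $\Gamma_I$ has a normal subgroup embedding in the product of the groups just considered, with quotient a section of $\mathrm{Sym}(t-3)$. So it does not involve $\mathrm{Alt}(t-2)$.

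If $\operatorname{rk}\Pi=1$, then $\Pi\to\Omega/M$ has finite fibres. So $M$ acts trivially on $\Pi$ and has finitely many orbits on each fibre of $\pi_I$. Hence $G_{t-1}^\circ$ induces a subgroup of finite index in the point stabiliser, which is connected by (F3). ∎

### End of the proof

Transport $\pi_I$ by $G$ to every $(t-2)$-set in general position. Put
$$J=\{x_1,\dots,x_{t-1}\},\qquad y=x_t,\qquad K=G_J^\circ,\qquad s=\operatorname{rk}\Pi.$$
Identify $J$ with its index set. Write $\pi_i,\Pi_i$ for the quotient attached to $J\setminus\{i\}$.

The group $\Gamma_J$ acts on the disjoint union of the $\Pi_i$. Say that an element is *supported on* $S\subseteq J$ if it fixes $\Pi_i$ pointwise for all $i\notin S$. Let $\Lambda=(\Gamma_J)_y$, which induces $\mathrm{Sym}(J)$.

**Step 1. Each 3-cycle of $J$ is induced by an element of $\Lambda$ supported on its three indices.**

By Proposition 8.1, the elements of $\Lambda$ supported on $J\setminus\{i\}$ induce a nontrivial normal subgroup of $\mathrm{Sym}(J\setminus\{i\})$. So they induce at least the alternating group.

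Suppose that $g$ and $h$ are supported on $S$ and $S'$, and that both move only indices in $S\cap S'$. Then $[g,h]$ is supported on $S\cap S'$. Since alternating groups are perfect, the elements supported on $S$ induce at least $\mathrm{Alt}(S)$ whenever $|S|\ge5$.

Now take two 5-sets meeting only in $i$, and elements $g,h$ supported on them that move $i$. By the classical commutator calculation of Bochert, $ghg^{-1}h^{-1}$ is supported on $\{i,g(i),h(i)\}$ and induces a 3-cycle. Conjugating in $\Lambda$ gives all 3-cycles.

**Step 2. A rank inequality.**

Let $\bar K$ be the group induced by $K$ on the union, and let $K_{ij}\le\bar K$ consist of the elements supported on $\{i,j\}$. Let $N_i$ be the group induced by $K_{ij}$ on $\Pi_i$. It is normalised by $K$, and by Step 1 it does not depend on $j$. Put $e=\operatorname{rk}N_i\pi_i(y)$, which does not depend on $i$.

Let $g\in\bar K$ be supported on $\{i,j,l\}$. Take $\tau$ from Step 1 inducing $(i\,u\,v)$, with $u,v$ new indices. Then $g\,\tau g^{-1}\tau^{-1}$ lies in $K_{iu}$ and agrees with $g$ on $\Pi_i$. So $g$ acts on $\Pi_i$ as an element of $N_i$, and likewise on $\Pi_j$ and $\Pi_l$.

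This applies to $g=[h,\sigma]$ for any $h\in\bar K$ and any $\sigma$ from Step 1. So these elements $\sigma$ commute with $K$ on the union of the sets $\Pi_i/N_i$. They permute the points $N_i\pi_i(y)$ transitively. Hence all these points have the same stabiliser $K_0$ in $K$, of corank $s-e$.

The group $K_0$ contains $K_y$, and its image contains every $K_{i1}$. So its orbit through $(\pi_i(y))_{i\ne1}$ has rank at least $(t-2)e$. Therefore
$$t-2\ \ge\ n\ \ge\ (s-e)+(t-2)e.\tag{6}$$

**Step 3. $e\ne0$.**

Suppose $e=0$. For $(I',y)$ in general position with $|I'|=t-2$, consider the connected stabiliser of $\pi_{I'}(y)$ in $G_{I'}$. Let $p(I')$ be the generic type of its orbit through $y$. This type has rank $n-s$.

The group $K_0^\circ$ fixes every $\pi_i(y)$, and $K_0^\circ y$ has rank $n-s$. So the types $p(J\setminus\{i\})$ all coincide. The same holds for every $(t-1)$-set in general position with $y$. Exchanging one point at a time, we see that $p(I')$ is a single type $p$ for all $I'$ generic over $y$.

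It follows that $G_y$ fixes $p$. The stabiliser $G_p$ is proper, and its orbit through $y$ has rank at least $n-s$. So $G/G_p$ is an infinite quotient of $X$ of rank at most $s$. By minimality, $s=n$.

Then $\pi_i$ has finite fibres. So the kernel of $\Gamma_{J\setminus\{i\}}$ on $\Pi_i$ is finite. It is centralised by the connected transitive group $G^\circ_{J\setminus\{i\}}$, so it is semiregular on $\Omega_{J\setminus\{i\}}$. But by Step 1 it contains a nontrivial element fixing $y$. This is a contradiction.

**Step 4. The final contradiction.**

By (6), $s=e=1$ and $n=t-2$. By (F3), $\Gamma_I$ induces $\mathrm{AGL}_1(F)$ or $\mathrm{PGL}_2(F)$ on $\Pi$. By Proposition 8.1, $K$ induces $F^*$ or $\mathrm{AGL}_1(F)$, respectively.

The product $\prod_{i\ne1}N_i$ of $n$ isomorphic groups is a section of $K$. By Lemma 5.2(c), $N_i$ contains no nontrivial 2-torus. Since $N_i$ is infinite, we are in the $\mathrm{PGL}_2$ case and $N_i^\circ$ is the translation group.

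The normal subgroup $K^*=\langle K_{ij}^\circ\rangle$ of $\bar K$ therefore acts by translations on each $\Pi_i$. Its orbit through $(\pi_i(y))_{i\in J}$ has rank $n$, so it is the whole $K$-orbit. The group $K_y$ has finite index in the stabiliser of this tuple. Hence $K_y\le G_t$ maps onto the connected quotient $\mathrm{AGL}_1(F)/F^+=F^*$.

Consequently $T_t$ acts nontrivially on $\Pi=\mathbb P^1(F)$. It fixes the distinct points $\pi_I(x_{t-1})$ and $\pi_I(x_t)$.

By Lemma 5.2(a), $t$ is not split. So some element $g$ centralising $T_t$ induces $(x_1\,x_2)(x_{t-1}\,x_t)$. It lies in $\Gamma_I$, and acts on $\mathbb P^1(F)$ as a projective transformation exchanging the two fixed points of $T_t$. It therefore inverts the image of $T_t$. But a nontrivial 2-torus cannot be both centralised and inverted by the same element.

So $t-1$ is split, and Proposition 6.1 completes the proof of the Theorem. ∎
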